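\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newtheorem{Question}{Question}
\allowdisplaybreaks

\begin{document}

\title{The sharp Morrey constant in the plane, and its asymptotics in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sharp constant $C_{n,p}$ in Morrey's inequality for $n=2$ and every $p>2$, together with an extremal function. In every dimension $n\ge2$ we prove that $C_{n,p}^p\sim(ep)^{(n-1)/2}$ as $p\to\infty$, and we give an explicit upper bound with the same asymptotics. The asymptotic analysis carries over to Euclidean space a renormalization that Ge, Liu and Zhang introduced for graph $p$-Laplacians. The planar formula also uses the hodograph transformation. We then renormalize the first Dirichlet eigenvalue of the $p$-Laplacian in the same way. We show that no fixed periodic set of punctures minimizes it at given inradius when $p$ is large, and that it need not increase with $p$ on smooth convex domains of inradius less than one.
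\end{abstract}

\section{Introduction}

Finding best constants in Sobolev-type inequalities is an old problem of the calculus of variations. For $1<p<n$, the sharp Sobolev inequality on $\R^n$ was obtained by Aubin \cite{Aubin} and Talenti \cite{Talenti76} in 1976. Its counterpart for $p>n$ is Morrey's inequality
\begin{equation}\label{eq:Morrey}
\sup_{x\ne y}\frac{|f(x)-f(y)|}{|x-y|^{1-n/p}}\le C_{n,p}\left(\int_{\R^n}|\nabla f|^p\right)^{1/p},
\end{equation}
where $C_{n,p}$ denotes the smallest admissible constant. H\"older's inequality gives $C_{1,p}=1$. To our knowledge, $C_{n,p}$ has not been determined for any pair with $2\le n<p<\infty$.

Talenti \cite{Talenti94} used symmetrization to find the sharp form of a related inequality, in which $\|f\|_\infty$ is bounded in terms of the measure of the support. The extremals of \eqref{eq:Morrey}, however, are not radial. Hynd and Seuffert \cite{HS} proved that they exist, are unique up to the natural symmetries, and are $p$-harmonic outside two points. They left the value of the constant open. Hynd, Larson and Lindgren \cite{HLL} estimated the decay of the extremals at infinity. It is also known that $C_{n,p}\to1$ as $p\to\infty$; see Brasco, Prinari and Zagati \cite{BPZ}. This limit does not determine even the order of growth of $C_{n,p}^p$.

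A similar loss of information occurs for the variational eigenvalues $\lambda_k^{(p)}$ of a graph $p$-Laplacian. Ge, Liu and Zhang \cite{GLZ} avoid it by studying the limit of $2^{-p}\lambda_k^{(p)}$ instead of the limit of the $p$-th root. They transport test functions by a power map, so that the exponent enters through a power mean. The power mean is monotone in $p$ and tends to a geometric mean, which gives a new limiting variational problem.

We follow this idea for \eqref{eq:Morrey}. The role of an edge is played by a tube of width $p^{-1/2}$ joining the two points, and the limiting problem is solved by the Gaussian isoperimetric function. We obtain (see Theorem \ref{thm:limit})
\[
C_{n,p}^p\le p^{\frac{n-1}{2}}\left(\frac{p-1}{p-n}\right)^{\frac{p+n-2}{2}}
\qquad\text{and}\qquad
\lim_{p\to\infty}p^{-\frac{n-1}{2}}C_{n,p}^p=e^{\frac{n-1}{2}}.
\]

That proof pairs a flow with a test function. The resulting bounds agree at finite $p$ when the flow is proportional to the image of the gradient under the power map $\xi\mapsto|\xi|^{p-2}\xi$. In the plane we construct such a pair exactly, by means of a second and classical tool, the hodograph transformation. This solves the planar problem: for every $p>2$,
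\begin{equation}\label{eq:main}
C_{2,p}^p=\sqrt{\frac{(p-1)^{p-1}}{(p-2)^{p-2}}}\;
\exp\int_0^\infty\log\coth\left(\frac\pi2\sqrt{\frac{x^2+(p-2)^2}{p-1}}\right)\rho_p(x)\,dx,
\end{equation}
where $\rho_p$ is the probability density
\[
\rho_p(x):=\frac{4p(p-1)(p-2)}{\pi\,(x^2+(p-2)^2)(x^2+p^2)},\qquad x>0.
\]
See Theorem \ref{thm:plane}, which also gives a product formula. For $n\ge3$ we do not determine $C_{n,p}$ at finite $p$.

The same renormalization is useful for the first Dirichlet eigenvalue $\lambda_p(\Omega)$ of the $p$-Laplacian. Write $R_\Omega$ for the inradius. We show that $R_\Omega^p\lambda_p(\Omega)$ is at least of order $p^{(n+1)/2}$ when $\Omega$ is the complement of a periodic point set, while its infimum over all open sets has order $p$ (Theorem \ref{thm:inradius}). In particular, the hexagonal pattern of punctures is not optimal for large $p$. We also show that the monotonicity threshold of Bocea and Mih\u{a}ilescu \cite{BM} is strictly less than $1$ in every dimension $n\ge2$ (Theorem \ref{thm:nonmono}).

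Section \ref{sec:pre} fixes notation. The limit $p\to\infty$ is treated in Section \ref{sec:limit}, and the planar problem in Section \ref{sec:plane}. Eigenvalues are the subject of Section \ref{sec:eigen}. Section \ref{sec:exam} contains examples, and Section \ref{sec:outlook} lists the questions that remain.

\section{Preliminaries}\label{sec:pre}

Throughout, $p>n\ge2$, $p':=p/(p-1)$ and $d:=n-1$. A function with $\nabla f\in L^p(\R^n)$ is identified with its continuous representative. Since \eqref{eq:Morrey} is invariant under similarities,
\begin{equation}\label{eq:twopoint}
C_{n,p}^p=\sup_f\frac{|f(e_1)-f(0)|^p}{\int_{\R^n}|\nabla f|^p},
\end{equation}
where $f$ ranges over nonconstant functions with $\nabla f\in L^p$. It suffices to take $f\in C_c^\infty(\R^n)$. Indeed, $(f-f(0))/|x|\in L^p$ by Hardy's inequality, so $f-f(0)$ can be cut off at large radii and then mollified.

\begin{defn}[Power means]
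For a positive random variable $Z$ and $\tau>0$, put
\[
M_\tau(Z):=(\E Z^\tau)^{1/\tau},\qquad M_0(Z):=\exp\E\log Z.
\]
Functions on $[0,1]$ are regarded as random variables with respect to Lebesgue measure.
\end{defn}

By Jensen's inequality, $M_\tau(Z)$ is nondecreasing in $\tau\ge0$. The limit used in \cite{GLZ} is the two-point case $2^{-p}(a^{1/p}+b^{1/p})^p\downarrow\sqrt{ab}$.

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. The \emph{Gaussian isoperimetric function} $I:=\varphi\circ\Phi^{-1}$, familiar from \cite{Bobkov}, satisfies
\begin{equation}\label{eq:I}
I(0)=I(1)=0,\qquad I'=-\Phi^{-1},\qquad II''=-1,\qquad \int_0^1\log\bigl(\sqrt{2\pi}\,I\bigr)=-\frac12.
\end{equation}

For an open set $\Omega\subsetneq\R^n$, let $\delta(x):=\operatorname{dist}(x,\R^n\setminus\Omega)$, and define
\[
R_\Omega:=\sup\delta,\qquad
\lambda_p(\Omega):=\inf_{0\ne u\in C_c^\infty(\Omega)}\frac{\int|\nabla u|^p}{\int|u|^p}.
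\]

\section{The renormalized Morrey constant}\label{sec:limit}

This section identifies the growth of $C_{n,p}^p$ in every dimension.

\begin{theorem}\label{thm:limit}
For all $p>n\ge2$,
\begin{equation}\label{eq:upper}
C_{n,p}^p\le p^{d/2}\left(\frac{p-1}{p-n}\right)^{(p+n-2)/2}.
\end{equation}
Moreover, $p^{-d/2}C_{n,p}^p\to e^{d/2}$ as $p\to\infty$.
\end{theorem}

Taking $p$-th roots recovers the known limit $C_{n,p}\to1$. The proof rests on two lemmas. The first is the classical device of averaging over a pencil of curves, written so that the constant is a power mean.

\begin{lemma}\label{lem:pencil}
Let $r$ be absolutely continuous on $[0,1]$, positive on $(0,1)$ and zero at both ends. Let $S$ be uniform on $(0,1)$, and let $Y$ be an independent random vector in $\R^d$ with density $g$. For $\varepsilon>0$ put
\[
P:=(S,\varepsilon r(S)Y),\qquad Z:=r(S)^{-d}g(Y)\bigl(1+\varepsilon^2r'(S)^2|Y|^2\bigr)^{p/2}.
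\]
If $P$ lies almost surely in a closed set $D$, then every $f\in C^1(\R^n)$ satisfies
\[
|f(e_1)-f(0)|^p\le\varepsilon^{-d}M_{1/(p-1)}(Z)\int_D|\nabla f|^p.
\]
\end{lemma}

\begin{proof}
The curve $s\mapsto(s,\varepsilon r(s)Y)$ joins $0$ to $e_1$. Let $V$ be its speed at time $S$, and let $m$ be the density of $P$. Then $m(P)=(\varepsilon r(S))^{-d}g(Y)$, so $m(P)V^p=\varepsilon^{-d}Z$. By H\"older's inequality,
\[
|f(e_1)-f(0)|\le\E\bigl[|\nabla f(P)|V\bigr]
\le\left(\E\frac{|\nabla f(P)|^p}{m(P)}\right)^{\frac1p}
\left(\E\bigl(m(P)V^p\bigr)^{\frac1{p-1}}\right)^{\frac{p-1}p}.
\]
The first expectation on the right is at most $\int_D|\nabla f|^p$.
\end{proof}

The second lemma produces test functions by applying a power map to a fixed profile.

\begin{lemma}\label{lem:test}
Let $r$ be smooth near $[0,1]$, with $r>0$ and $A:=-r''/r>0$. Put $h:=(2\pi/A)^{d/2}$. Then
\[
\liminf_{p\to\infty}p^{-d/2}C_{n,p}^p\ge M_0(1/h).
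\]
\end{lemma}

\begin{proof}
Write $x=(s,y)\in\R\times\R^d$ and $B:=r'/r$, so that $B'+B^2=-A$. The function $f_0:=s+\frac12B(s)|y|^2$ satisfies
\begin{equation}\label{eq:f0}
|\nabla f_0|^2=1-A(s)|y|^2+\tfrac14B'(s)^2|y|^4.
\end{equation}
Hence, for small $\gamma,c>0$, we have $|\nabla f_0|^2\le1-c|y|^2$ on the convex set $T:=[-\gamma,1+\gamma]\times\{|y|\le\gamma\}$. Extend $f_0|_T$ to a $1$-Lipschitz function with compact support, again called $f_0$.

Let $f_1:=\frac12(1+|x|-|x-e_1|)$. If $\omega$ is the angle between $x$ and $x-e_1$, then $|\nabla f_1|=\sin(\omega/2)$, and
\[
1-|\nabla f_1|^2\ge\tfrac14\sin^2\omega=\frac{|y|^2}{4|x|^2|x-e_1|^2}.
\]
After decreasing $c$, we have $|\nabla f_1|^2\le1-c|y|^2$ on $T$. Outside $T$ we have $\sup|\nabla f_1|<1$ and $|\nabla f_1|=O(1/|x|)$.

Fix $\eta\in(0,1)$, and define
\[
f:=(1-\eta)f_0+\eta f_1,\qquad
F_p(t):=\int_0^t\mathbf 1_{[0,1]}h^{-1/p},\qquad u_p:=F_p\circ f.
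\]
Since $f(0)=0$ and $f(e_1)=1$, the monotonicity of power means gives
\begin{equation}\label{eq:num}
|u_p(e_1)-u_p(0)|^p=M_{1/p}(1/h)\ge M_0(1/h).
\end{equation}
Also $|\nabla u_p|^p=\chi|\nabla f|^p$ almost everywhere, where $\chi:=(\mathbf 1_{[0,1]}/h)\circ f$ does not depend on $p$ and is bounded independently of $\eta$.

Outside $T$, the function $|\nabla f|$ belongs to $L^{n+1}$ and is bounded by a constant less than $1$. This region therefore contributes an exponentially small amount to $\int|\nabla u_p|^p$. On $T$, convexity gives $|\nabla f|^p\le|\nabla f_0|^p+\eta|\nabla f_1|^p$, and $p^{d/2}\int_T|\nabla f_1|^p$ is bounded.

On the axis of $T$ we have $f(s,0)=s$ for $s\in[0,1]$, and $f(s,0)\notin[0,1]$ otherwise. Substituting $y=\zeta/\sqrt p$, and using \eqref{eq:f0} and dominated convergence, we obtain
\[
p^{d/2}\int_T\chi|\nabla f_0|^p\longrightarrow\int_0^1\frac1{h(s)}\int_{\R^d}e^{-A(s)|\zeta|^2/2}\,d\zeta\,ds=1.
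\]
Thus $\limsup_p p^{d/2}\int|\nabla u_p|^p\le1+C\eta$, with $C$ independent of $\eta$. Combine this with \eqref{eq:twopoint} and \eqref{eq:num}, and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Put $\tau:=1/(p-1)$, so that $d\tau<1$. Apply Lemma \ref{lem:pencil} with $r=I$, a standard Gaussian vector $Y$, and $\varepsilon^2=\tau(1-d\tau)$. The variable $X:=\Phi^{-1}(S)$ is standard normal. Since $p\tau/2=(1+\tau)/2\le1$, we have
\[
Z^\tau\le e^{\tau(dX^2-|Y|^2)/2}\left(1+\frac{1+\tau}2\varepsilon^2X^2|Y|^2\right).
\]
Gaussian integration yields
\[
\E Z^\tau\le(1-d\tau)^{-1/2}(1+\tau)^{-d/2}\left(1+\frac{d\tau}2\right).
\]
Raise this to the power $1/\tau$, and use $(1+d\tau/2)^{1/\tau}\le e^{d/2}$ and $(1+\tau)^{-1/\tau}\le(1+\tau)/e$. We get
\[
C_{n,p}^p\le\left(\frac{1+\tau}{\tau}\right)^{d/2}(1-d\tau)^{-(d+1/\tau)/2},
\]
which is \eqref{eq:upper}. In particular, $\limsup_p p^{-d/2}C_{n,p}^p\le e^{d/2}$.

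For the opposite inequality, apply Lemma \ref{lem:test} to $r(s)=I(\alpha+(1-2\alpha)s)$ with $0<\alpha<\frac12$. By \eqref{eq:I}, we have $h=\bigl(\sqrt{2\pi}\,r/(1-2\alpha)\bigr)^d$, and $M_0(1/h)\to e^{d/2}$ as $\alpha\to0$.
\end{proof}

\section{The sharp constant in the plane}\label{sec:plane}

We now take $n=2$, fix $p>2$, and write $\nu:=p-2$. For $m>0$, let $a_m$ be the positive root of
\[
a_m(a_m+\nu)=(p-1)m^2.
\]
Then $a_m$ increases to infinity with $m$, and $a_1=1$. Define
\[
K(s):=\prod_{j=1}^\infty\frac{1+s/a_{j-1/2}}{1+s/a_j},\qquad
U:=\frac{p-1}{\nu}K(\nu),\qquad L:=K(p-1).
\]
The product converges because $\sum_j(1/a_{j-1/2}-1/a_j)\le1/a_{1/2}$. It defines a meromorphic function whose zeros and poles are all negative.

\begin{theorem}\label{thm:plane}
For every $p>2$,
\begin{equation}\label{eq:product}
C_{2,p}^p=\frac{U^{p-1}}{\pi L^{p-2}}
=\frac1\pi\left(\frac{p-1}{p-2}\right)^{p-1}\frac{K(p-2)^{p-1}}{K(p-1)^{p-2}}.
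\end{equation}
Equivalently, \eqref{eq:main} holds.
\end{theorem}

The hodograph transformation goes back to Chaplygin, and Aronsson \cite{Aronsson} used it to construct $p$-harmonic functions. It has been combined with transform and Wiener--Hopf methods in the mechanics of power-law materials; see Amazigo \cite{Amazigo} and Atkinson and Champion \cite{AC}. We apply these methods to the two-pole problem behind \eqref{eq:Morrey}. We construct a candidate on a quadrant, in coordinates where its gradient is $e^t(\cos\theta,\sin\theta)$, and then check directly that it is extremal.

Let $\kappa=\kappa(s)$ satisfy $(p-1)\kappa^2=s(\nu-s)$, with $\re\kappa\ge0$. Let $\ell$ be the line $\re s=\nu/2$, oriented upward. On $\ell$ we have $\nu-s=\bar s$ and $\kappa=|s|/\sqrt{p-1}$.

\begin{lemma}\label{lem:K}
We have
\begin{equation}\label{eq:factor}
K(s)K(\nu-s)=K(\nu)\,\pi\kappa\coth(\pi\kappa).
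\end{equation}
Moreover, $|K(s)|^2/|s|$ lies between two positive constants on $\{\re s\ge\nu/2\}$.
\end{lemma}

\begin{proof}
By the definition of $a_m$,
\[
\frac{(1+s/a_m)(1+(\nu-s)/a_m)}{1+\nu/a_m}=1+\frac{\kappa^2}{m^2}.
\]
So \eqref{eq:factor} follows from the product expansions of $\cosh$ and $\sinh$. On $\ell$, the left side of \eqref{eq:factor} is $|K(s)|^2$, which gives the second assertion there. For $\re s>0$,
\[
\left|\frac{K'(s)}{K(s)}\right|
=\left|\sum_j\int_{a_{j-1/2}}^{a_j}\frac{da}{(a+s)^2}\right|
\le\int_0^\infty\frac{da}{a^2+|s|^2}=\frac{\pi}{2|s|}.
\]
Hence $\log|K|$ changes by at most $\pi^2/4$ along the shorter arc, centred at $0$, that joins a point of $\{\re s\ge\nu/2\}$ to $\ell$.
\end{proof}

For $0\le\theta\le\pi$, put
\[
W(s,\theta):=\frac{K(s)}s\,\frac{\sinh(\kappa(\pi-\theta))}{\kappa\cosh(\pi\kappa)}.
\]
This is even in $\kappa$, hence meromorphic in $s$. It satisfies $(p-1)W_{\theta\theta}=s(\nu-s)W$. Using \eqref{eq:factor}, we find
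\begin{equation}\label{eq:Wbdry}
W(s,0)=\frac{\pi K(\nu)}{sK(\nu-s)},\qquad W_\theta(s,0)=-\frac{K(s)}s,\qquad W(s,\pi)=0.
\end{equation}
On the closure of the strip $\Sigma:=\R\times(0,\pi)$, define
\begin{align*}
w(t,\theta)&:=\frac1{2\pi i}\int_\ell We^{st}\,ds,\\
v(t,\theta)&:=\frac{p-1}{2\pi i}\int_\ell\frac{W_\theta}{s-\nu}\,e^{(s-\nu)t}\,ds,\\
z(t,\theta)&:=\frac{e^{i\theta}}{2\pi i}\int_\ell\frac{(p-1)W_\theta-isW}{s-p+1}\,e^{(s-p+1)t}\,ds.
\end{align*}
By Lemma \ref{lem:K}, the factors multiplying the exponentials are $O(|s|^{-3/2}e^{-\theta\re\kappa})$ as $|\im s|\to\infty$. This holds uniformly in $\theta$ and in $\nu/2\le\re s\le p-1$. Thus the three functions are continuous on $\overline\Sigma$ and smooth in $\Sigma$. Since $W(\bar s,\theta)=\overline{W(s,\theta)}$, both $w$ and $v$ are real.

Differentiating under the integral sign gives
\begin{align*}
v_t&=(p-1)e^{-\nu t}w_\theta,& z_t&=e^{i\theta-(p-1)t}\bigl((p-1)w_\theta-iw_t\bigr),\\
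v_\theta&=-e^{-\nu t}w_t,& z_\theta&=-e^{i\theta-(p-1)t}(w_t+iw_\theta).
\end{align*}
Consequently,
\begin{gather}
dz=e^{i\theta}\bigl(e^{-t}\,dv-ie^{-(p-1)t}\,dw\bigr),\label{eq:dz}\\
\det Dz=-e^{-2(p-1)t}\bigl(w_t^2+(p-1)w_\theta^2\bigr).\label{eq:Jac}
\end{gather}

\begin{lemma}\label{lem:bdry}
The following hold.
\begin{itemize}
\item[(i)] For $t\ge0$, we have $w(t,0)=\pi$ and $\im z(t,0)=0$.
\item[(ii)] For $t\le0$, we have $v(t,0)=U$ and $\re z(t,0)=L$.
\item[(iii)] For all $t$, we have $w(t,\pi)=0$ and $\im z(t,\pi)=0$.
\item[(iv)] As $t\to+\infty$, both $v$ and $z$ tend to $0$ uniformly in $\theta$.
\item[(v)] Let $b:=\nu+a_{1/2}<p-1$. There is $c>0$ such that, as $t\to-\infty$ and uniformly in $\theta$,
\[
e^{(p-1-b)t}z(t,\theta)\longrightarrow c\,e^{i\theta}\left(\frac{p-1}2\sin\frac\theta2+ib\cos\frac\theta2\right).
\]
\end{itemize}
\end{lemma}

\begin{proof}
At $\theta=0$, the term containing $W_\theta$ gives $\re z$, and the term containing $W$ gives $\im z$. We use \eqref{eq:Wbdry} and close the contour by large half circles. In each case below, Lemma \ref{lem:K} shows that the integrand is $O(|s|^{-3/2})$ on them.

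For $t\ge0$, close to the left. The integrand of $w(t,0)$ has only the pole $s=0$ there, with residue $\pi$. The integrand of $\im z(t,0)$ has no pole. This proves (i).

For $t\le0$, close to the right. The integrands of $v(t,0)$ and $\re z(t,0)$ have only the poles $s=\nu$ and $s=p-1$, respectively. These contribute $(p-1)K(\nu)/\nu$ and $K(p-1)$, which proves (ii).

Statement (iii) follows from $W(s,\pi)=0$. For (iv), the definitions give $v=O(e^{-\nu t/2})$ and $z=O(e^{-pt/2})$.

For (v), note that $\cosh(\pi\kappa)$ vanishes exactly at $s=-a_{j-1/2}$ and $s=\nu+a_{j-1/2}$. So the only pole of $W$ with $\nu/2\le\re s\le p-1$ is $b$. Near $b$ we may use $\kappa=ik$, where $k=\sqrt{s(s-\nu)/(p-1)}$ satisfies $k(b)=\frac12$ and $k'(b)>0$. Then
\[
W=\frac{K(s)}s\,\frac{\sin(k(\pi-\theta))}{k\cos(\pi k)},
\]
so its residue at $b$ is $-c_0\cos(\theta/2)$ for some $c_0>0$. Move the contour defining $z$ to a line $\re s=b'$, with $b<b'<p-1$. The new integral is $O(e^{(b'-p+1)t})$, and the residue gives (v) with $c=c_0/(p-1-b)$.
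\end{proof}

\begin{lemma}\label{lem:diffeo}
The map $z$ is a diffeomorphism of $\Sigma$ onto the quadrant
\[
Q:=\{x+iy:\ x<L,\ y>0\}.
\]
\end{lemma}

\begin{proof}
We first show that $w_t>0$ in $\Sigma$. Put $b_m:=a_m+\nu$ and $q_j:=b_{j-1/2}/b_j\in(0,1)$. With $s=\nu/2+i\xi$, the Fourier transform of the tempered distribution $e^{-\nu t/2}\partial_tw(t,0)$ is
\[
sW(s,0)=\pi\prod_{j=1}^\infty\frac{1-s/b_j}{1-s/b_{j-1/2}}
=\pi\prod_{j=1}^\infty\left(q_j+(1-q_j)\frac{b_{j-1/2}}{b_{j-1/2}-s}\right).
\]
Each factor is the Fourier transform of a finite positive measure, because $1/(\beta-s)=\int_{-\infty}^0e^{(\beta-s)t}\,dt$ for $\beta>\nu/2$. So are the partial products. They converge pointwise and are bounded by their values at $\xi=0$, so they converge as tempered distributions. Hence $w(\cdot,0)$ is nondecreasing.

For $h>0$, the function $V:=e^{-\nu t/2}\bigl(w(t+h,\theta)-w(t,\theta)\bigr)$ solves
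\[
V_{tt}+(p-1)V_{\theta\theta}=\frac{\nu^2}4V.
\]
It is nonnegative on $\partial\Sigma$. It tends to $0$ uniformly as $|t|\to\infty$ by the Riemann--Lebesgue lemma, since the functions $W(\cdot,\theta)$ form a compact subset of $L^1(\ell)$. The maximum principle gives $V\ge0$, so $w_t\ge0$. The function $e^{-\nu t/2}w_t$ solves the same equation and is not identically zero. By the strong maximum principle, $w_t>0$. Thus, by \eqref{eq:Jac}, $z$ is a local diffeomorphism that reverses orientation.

Now fix a point $\zeta$ on neither of the lines $\{y=0\}$ and $\{x=L\}$. For large $T$, follow the boundary of $[-T,T]\times[0,\pi]$ counterclockwise, starting at $(-T,0)$. By Lemma \ref{lem:bdry}, its image consists of four pieces:
\begin{itemize}
\item a path in $\{x=L\}$ from a point with large positive imaginary part to $L$;
\item a path from $L$ to a point near $0$, lying in the real axis or in a small disc about $0$;
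\item a path in the real axis from there to a large negative number;
\item a path far from the origin, along which the argument changes by $-\pi/2+o(1)$.
\end{itemize}
For the last piece, observe that the bracket in Lemma \ref{lem:bdry}(v) is nonzero and stays in the closed first quadrant. The argument of the limit in (v) therefore changes by $\pi-\pi/2$ as $\theta$ runs from $0$ to $\pi$.

The winding number of this curve about $\zeta$ is thus $-1$ if $\zeta\in Q$, and $0$ otherwise. Since the Jacobian is negative, $\zeta$ has exactly one preimage in the rectangle in the first case, and none in the second. Let $T\to\infty$. Every point of $Q$ has exactly one preimage in $\Sigma$, and $z(\Sigma)$ is contained in the union of $Q$ and the two lines. As $z(\Sigma)$ is open, it equals $Q$.
\end{proof}

From now on we also regard $v$ and $w$ as functions of $(x,y)\in Q$. By \eqref{eq:dz},
\begin{equation}\label{eq:grad}
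\nabla v=e^t(\cos\theta,\sin\theta),\qquad \nabla w=e^{(p-1)t}(\sin\theta,-\cos\theta).
\end{equation}

\begin{lemma}\label{lem:energy}
We have
\[
\int_Q|\nabla v|^p=\int_Q|\nabla w|^{p'}=\pi U.
\]
The function $v$ extends continuously to $\overline Q$, with $v(0)=0$ and $v=U$ on $\{x=L\}$. The function $w$ extends continuously to $\overline Q\setminus\{0\}$, with $w(x,0)=0$ for $x<0$ and $w(x,0)=\pi$ for $0<x\le L$.
\end{lemma}

\begin{proof}
By \eqref{eq:grad}, \eqref{eq:Jac} and Plancherel's theorem, both integrals equal
\[
\int_\Sigma e^{-\nu t}\bigl(w_t^2+(p-1)w_\theta^2\bigr)
=\frac{p-1}{2\pi}\int_\R\int_0^\pi\bigl(\kappa^2|W|^2+|W_\theta|^2\bigr)\,d\theta\,d\xi,
\]
where $s=\nu/2+i\xi$. Integration by parts and \eqref{eq:Wbdry} show that the inner integral is
\[
-W_\theta(s,0)\overline{W(s,0)}=\frac{\pi K(\nu)}{|s|^2}.
\]
Since $\int_\R|s|^{-2}\,d\xi=2\pi/\nu$, the total is $\pi U$.

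As $p>2$, the function $v$ extends continuously to $\overline Q$, and $v(0)=0$ by Lemma \ref{lem:bdry}(iv). That statement also shows that $t$ is bounded above away from $z=0$. By \eqref{eq:grad}, $w$ is therefore locally Lipschitz on $\overline Q\setminus\{0\}$.

By the intermediate value theorem, the images of the three boundary pieces in Lemma \ref{lem:bdry}(i)--(iii) contain $(0,L]$, $L+i[0,\infty)$ and $(-\infty,0)$, respectively. The stated boundary values follow by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Extend $v-U$ from $Q$ to the plane, evenly across $\{y=0\}$ and oddly across $\{x=L\}$. By Lemma \ref{lem:energy}, the resulting function $f_*$ is continuous and satisfies
\[
f_*(2L,0)-f_*(0,0)=2U,\qquad \int_{\R^2}|\nabla f_*|^p=4\pi U.
\]
Therefore
\[
C_{2,p}^p\ge\frac{(2U)^p}{(2L)^{p-2}\,4\pi U}=\frac{U^{p-1}}{\pi L^{p-2}}.
\]

Conversely, let $f\in C_c^\infty(\R^2)$, and put
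\[
\phi(x,y):=\tfrac14\bigl(f(x,y)+f(x,-y)-f(2L-x,y)-f(2L-x,-y)\bigr).
\]
Then $\phi=0$ on $\{x=L\}$ and $2\phi(0,0)=f(0,0)-f(2L,0)$. By convexity and symmetry, $\int_Q|\nabla\phi|^p\le\frac14\int_{\R^2}|\nabla f|^p$. Integrating by parts and using the trace of $w$ from Lemma \ref{lem:energy}, we get
\[
\int_Q(\phi_xw_y-\phi_yw_x)=-\int_{-\infty}^Lw(x,0)\phi_x(x,0)\,dx=\pi\phi(0,0).
\]
H\"older's inequality now gives $\pi^p|\phi(0,0)|^p\le\frac14(\pi U)^{p-1}\int_{\R^2}|\nabla f|^p$. In other words,
\[
\frac{|f(0,0)-f(2L,0)|^p}{(2L)^{p-2}}\le\frac{U^{p-1}}{\pi L^{p-2}}\int_{\R^2}|\nabla f|^p.
\]
This proves \eqref{eq:product}, and shows that $f_*$ is extremal.

It remains to derive \eqref{eq:main}. By Lemma \ref{lem:K}, the function
\[
H(s):=\log\left|\frac{\sqrt{p-1}\,K(s)^2}{\pi K(\nu)\,s}\right|
\]
is bounded and harmonic on $\{\re s\ge\nu/2\}$. Its value at $s=(\nu+ix)/2$ is
\[
G(x):=\log\coth\left(\frac\pi2\sqrt{\frac{x^2+\nu^2}{p-1}}\right).
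\]
Poisson's formula gives
\[
H(\nu)=\frac2\pi\int_0^\infty\frac{\nu\,G(x)}{x^2+\nu^2}\,dx,\qquad
H(p-1)=\frac2\pi\int_0^\infty\frac{p\,G(x)}{x^2+p^2}\,dx.
\]
By the definition of $H$, we have $U=\pi\sqrt{p-1}\,e^{H(\nu)}$ and $L^2=\pi^2\nu\,e^{H(\nu)+H(p-1)}$. Hence
\[
\frac{U^{p-1}}{\pi L^{p-2}}=\sqrt{\frac{(p-1)^{p-1}}{\nu^{\nu}}}\;
\exp\left(\frac p2H(\nu)-\frac\nu2H(p-1)\right).
\]
Since $p^2-\nu^2=4(p-1)$, the exponent equals $\int_0^\infty G\rho_p$. The same computation with $G$ replaced by $1$ shows that $\rho_p$ has total mass $1$.
\end{proof}

\section{Principal frequencies}\label{sec:eigen}

This section concerns the renormalized eigenvalue $R_\Omega^p\lambda_p(\Omega)$.

For $p>n$, this quantity is bounded below over all open sets of finite inradius; see Poliquin \cite{Poliquin}. Bozzola and Brasco \cite{BB} give a constant whose $p$-th root has the correct limit as $p\to\infty$. Since points have positive capacity, complements of periodic point sets are natural candidates for the infimum. In the plane the first candidate is the hexagonal pattern; compare the discussion of generalized Cheeger inequalities in \cite{BBP}. We call a point set \emph{periodic} if it is a finite union of translates of a lattice of full rank.

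\begin{theorem}\label{thm:inradius}
For all $p>n\ge2$,
\begin{equation}\label{eq:inf}
p\left(\frac{p-n}{p-1}\right)^{p-1}\le\inf_{\Omega}R_\Omega^p\lambda_p(\Omega)\le p+1,
\end{equation}
where the infimum is over nonempty open sets of finite inradius. If $\R^n\setminus\Omega$ is a periodic point set, then there is $c(\Omega)>0$ such that
\begin{equation}\label{eq:periodic}
R_\Omega^p\lambda_p(\Omega)\ge c(\Omega)\,p^{(n+1)/2}\qquad\text{for all }p\ge2n.
\end{equation}
In particular, such a set $\Omega$ is not a minimizer once $p$ is large enough.
\end{theorem}

The lower bound in \eqref{eq:inf} is a variant of the usual vector field proof of Hardy's inequality. We include it to show that $p$ is the exact order of the infimum.

\begin{proof}
We may assume that $R_\Omega=1$. For the upper bound in \eqref{eq:inf}, take the slab $\{|x_n|<1\}$ and multiply $1-|x_n|$ by wider and wider cut-off functions.

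For the lower bound, recall that $\delta^2-|x|^2$ is concave. Hence $\Delta\delta\le(n-1)/\delta$ in $\Omega$ in the sense of distributions. Put $\alpha:=(p-n)/(p-1)$ and $X:=\alpha^{p-1}(\delta^{1-p}-\delta)\nabla\delta$. Since $0<\delta\le1$,
\[
-\operatorname{div}X\ge\alpha^{p-1}\bigl((p-n)(\delta^{-p}-1)+p\bigr),\qquad
(p-1)|X|^{p'}\le\alpha^{p-1}(p-n)(\delta^{-p}-1).
\]
Test the first inequality with $|u|^p$, where $u\in C_c^\infty(\Omega)$. Young's inequality gives $X\cdot\nabla|u|^p\le|\nabla u|^p+(p-1)|X|^{p'}|u|^p$. It follows that $\int|\nabla u|^p\ge p\alpha^{p-1}\int|u|^p$.

Now let $p\ge2n$. Apply Lemma \ref{lem:pencil} with $r(s)=\min\{s,1-s\}$, with $Y$ uniform in the unit ball, and with $\varepsilon=p^{-1/2}$. Then $|P|\le1$ and $Z\le Cr(S)^{-d}$. Hence $M_{1/(p-1)}(Z)\le CM_{1/(2d)}(r^{-d})$, which is finite and depends only on $n$. Rescale this estimate to the segment from $x$ to a nearest point of $\R^n\setminus\Omega$. For $u\in C_c^\infty(\Omega)$ we obtain
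\[
|u(x)|^p\le Cp^{d/2}\delta(x)^{p-n}\int_{B(x,1)}|\nabla u|^p.
\]
Integration in $x$ gives
\begin{equation}\label{eq:moment}
\lambda_p(\Omega)^{-1}\le Cp^{d/2}\sup_y\int_{B(y,1)}\delta^{p-n}.
\end{equation}

Suppose that $\R^n\setminus\Omega$ is periodic, and let $\delta(x_0)=1$. For every unit vector $e$, some puncture $\zeta$ nearest to $x_0$ satisfies $e\cdot(\zeta-x_0)>0$. Otherwise $\delta(x_0+te)>1$ for small $t>0$. By compactness of the unit sphere, $\delta(x)\le1-c|x-x_0|$ near $x_0$.

So the maximum points of $\delta$ are isolated, and hence finite in number modulo the lattice. After decreasing $c$, we have $\delta\le1-c\operatorname{dist}(\cdot,\{\delta=1\})$ everywhere. The supremum in \eqref{eq:moment} is therefore $O(p^{-n})$, which gives \eqref{eq:periodic}.
\end{proof}

On graphs, the renormalized eigenvalues are monotone in $p$ \cite{GLZ}. The Euclidean analogue was studied by Bocea and Mih\u{a}ilescu \cite{BM}. Let $m_n$ be the supremum of the numbers $m$ such that $p\mapsto\lambda_p(\Omega)$ is increasing on $(1,\infty)$ for every smooth bounded convex $\Omega\subset\R^n$ with $R_\Omega\le m$. They proved that $e^{-1}\le m_n\le1$. For intervals the threshold is $1$ \cite{KTT}. This value does not persist in any higher dimension.

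\begin{theorem}\label{thm:nonmono}
For every $n\ge2$, there are a smooth bounded convex domain $\Omega\subset\R^n$ with $R_\Omega<1$ and exponents $p<q$ such that $\lambda_q(\Omega)<\lambda_p(\Omega)$. Hence $m_n<1$.
\end{theorem}

\begin{proof}
The constants $c$ and $C$ below depend only on $n$. For small $h>0$, put
\[
\Omega_h:=B(0,1+h)\cap\{|x_n|<1\},\qquad p:=\frac1h,\qquad q:=\frac1h\log\frac1h.
\]
The inradius of $\Omega_h$ is $1$.

Let $\alpha=(p-n)/(p-1)$. If $u$ is radial and vanishes on the unit sphere, H\"older's inequality gives
\[
|u(r)|^p\le\left(\frac{1-r^\alpha}{\alpha}\right)^{p-1}\int_0^1|u'(t)|^pt^{n-1}\,dt.
\]
We have $1-r^\alpha\le1-r$ and $\int_0^1(1-r)^{p-1}r^{n-1}\,dr\le(n-1)!\,p^{-n}$. By Schwarz symmetrization, $\lambda_p(B(0,1))\ge cp^n$. Consequently,
\[
\lambda_p(\Omega_h)\ge(1+h)^{-p}\lambda_p(B(0,1))\ge ch^{-n}.
\]

For the exponent $q$, use the test function $u:=1-\max\{|x|/(1+h),|x_n|\}$ on $\Omega_h$. Since $u\ge1-|x|$, we have $\int u^q\ge cq^{-n}$. The gradient has length $1$ on a double cone of volume $O(h^{(n-1)/2})$, and length $1/(1+h)$ elsewhere. As $(1+h)^{-q}\le h^{1/2}$, we get
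\[
\lambda_q(\Omega_h)\le Cq^nh^{1/2}=Ch^{-n+1/2}\log^n\frac1h.
\]
Thus $\lambda_q(\Omega_h)<\lambda_p(\Omega_h)$ for small $h$.

Choose $\sigma<1$ with $\sigma^{-2q}\lambda_q(\Omega_h)<\lambda_p(\Omega_h)$, and a smooth convex domain $\Omega$ with $\sigma^2\Omega_h\subset\Omega\subset\sigma\Omega_h$. Domain monotonicity and scaling show that $\Omega$ has the required properties.
\end{proof}

\section{Examples}\label{sec:exam}

We record two ways of evaluating the planar constant.

\begin{example}
Since $\rho_p$ is a probability density and $\coth$ is decreasing, \eqref{eq:main} gives
\[
1<C_{2,p}^p\,\sqrt{\frac{(p-2)^{p-2}}{(p-1)^{p-1}}}<\coth\frac{\pi(p-2)}{2\sqrt{p-1}}.
\]
So the elementary factor in \eqref{eq:main} equals $C_{2,p}^p$ up to a relative error $O(e^{-\pi\sqrt p})$. That factor is asymptotic to $\sqrt{ep}$, which gives an independent proof of the limit in Theorem \ref{thm:limit} for $n=2$.
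\end{example}

\begin{example}
Numerical quadrature in \eqref{eq:main} gives $C_{2,3}\approx1.313$ and $C_{2,4}\approx1.278$. These values are not used in any proof.
\end{example}

\section{Conclusion and Outlook}\label{sec:outlook}

We have found the sharp Morrey constant in the plane for every $p>2$, and its renormalized limit in every dimension. For $n\ge3$ the extremal still depends on only two variables \cite{HS}. The reduced equation then contains the distance to the axis, however, and the hodograph transformation no longer makes it linear.

\begin{Question}
What is $C_{n,p}$ for $n\ge3$? Is $p^{-(n-1)/2}C_{n,p}^p$ decreasing in $p$, as the renormalized eigenvalues of \cite{GLZ} are?
\end{Question}

Theorems \ref{thm:inradius} and \ref{thm:nonmono} rule out the natural candidates in two extremal problems, but they do not identify the optimal constants.

\begin{Question}
Does $p^{-1}\inf_\Omega R_\Omega^p\lambda_p(\Omega)$ converge as $p\to\infty$, and if so, to what? What is the value of $m_n$?
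\end{Question}

\begin{thebibliography}{99}

\bibitem{Amazigo} J. C. Amazigo, Fully plastic crack in an infinite body under anti-plane shear, \emph{Internat. J. Solids Structures} 10 (1974).

\bibitem{Aronsson} G. Aronsson, On certain $p$-harmonic functions in the plane, \emph{Manuscripta Math.} 61 (1988).

\bibitem{AC} C. Atkinson and C. R. Champion, Some boundary-value problems for the equation $\nabla\cdot(|\nabla\varphi|^N\nabla\varphi)=0$, \emph{Quart. J. Mech. Appl. Math.} 37 (1984).

\bibitem{Aubin} T. Aubin, Probl\`emes isop\'erim\'etriques et espaces de Sobolev, \emph{J. Differential Geom.} 11 (1976).

\bibitem{Bobkov} S. G. Bobkov, An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space, \emph{Ann. Probab.} 25 (1997).

\bibitem{BM} M. Bocea and M. Mih\u{a}ilescu, On the monotonicity of the principal frequency of the $p$-Laplacian, \emph{Adv. Calc. Var.} 14 (2021).

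\bibitem{BB} F. Bozzola and L. Brasco, The role of topology and capacity in some bounds for principal frequencies, arXiv:2401.07797.

\bibitem{BPZ} L. Brasco, F. Prinari and A. C. Zagati, Sobolev embeddings and distance functions, \emph{Adv. Calc. Var.} 17 (2024).

\bibitem{BBP} L. Briani, G. Buttazzo and F. Prinari, On a class of Cheeger inequalities, \emph{Ann. Mat. Pura Appl.} 202 (2023).

\bibitem{GLZ} C. Ge, S. Liu and D. Zhang, New graph invariants based on $p$-Laplacian eigenvalues, arXiv preprint, October 2023.

\bibitem{HLL} R. Hynd, S. Larson and E. Lindgren, Decay of extremals of Morrey's inequality, \emph{Ark. Mat.} 62 (2024).

\bibitem{HS} R. Hynd and F. Seuffert, Extremal functions for Morrey's inequality, \emph{Arch. Ration. Mech. Anal.} 241 (2021).

\bibitem{KTT} R. Kajikiya, M. Tanaka and S. Tanaka, Bifurcation of positive solutions for the one-dimensional $(p,q)$-Laplace equation, \emph{Electron. J. Differential Equations} (2017).

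\bibitem{Poliquin} G. Poliquin, Principal frequency of the $p$-Laplacian and the inradius of Euclidean domains, arXiv:1410.1098.

\bibitem{Talenti76} G. Talenti, Best constant in Sobolev inequality, \emph{Ann. Mat. Pura Appl.} 110 (1976).

\bibitem{Talenti94} G. Talenti, Inequalities in rearrangement invariant function spaces, in \emph{Nonlinear Analysis, Function Spaces and Applications}, Vol.~5, Prometheus, Prague, 1994.

\end{thebibliography}

\end{document}
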